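\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{para}[equation]{}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fC}{\mathfrak C}
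\newcommand{\fn}{\mathfrak n}
\newcommand{\bC}{\mathbf C}
\newcommand{\bG}{\mathbf G}
\newcommand{\bd}{\mathbf d}
\newcommand{\sB}{\mathsf B}
\newcommand{\rH}{\mathrm H}
\newcommand{\dbar}{\bar\partial}
\newcommand{\lt}{(\!(t)\!)}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Convolution purity]{Convolution purity for Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
D.~Maulik, J.~Shen and Q.~Yin recently conjectured that the convolution
kernel of a dualizable Lagrangian fibration has a Mukai vector which, after
a twist, lies in a single degree. They proved this for compactified
Jacobians by means of deformation quantization. We prove the conjecture in
general, together with the full Fourier vanishing for the twisted Fourier
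transform. The main step is a vanishing theorem of Bott type for the Chern
character of a family of complexes whose obstruction to following a formal
deformation is nondegenerate.
\end{abstract}

\maketitle

\section{Introduction}

Let $f:M\to B$ be an abelian fibration of relative dimension $g\geq1$; that
is, a proper, flat, K\"ahler map of complex manifolds whose general fiber is
a $g$-dimensional complex torus. Suppose that $f$ is \emph{dualizable} in
the sense of Maulik, Shen and Yin~\cite{MSY1,MSY}. Roughly speaking, this
means that the family of dual tori extends to an abelian fibration
$f^\vee:N\to B$, and that the Poincar\'e bundle extends to the kernel $\cP$
of a derived equivalence (see~\ref{p.axioms}). The equivalence carries the
tensor product on $M$ to a convolution product on $N$. Its kernel $\cK$
lives on $N^3_B:=N\times_BN\times_BN$ and has a Mukai vector
$$
v(\cK):=\ch(\cK)\cup\sqrt{\td(N^3)}\in\rH^*_{N^3_B}(N^3).
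$$
Write $G(N):=1+\bigoplus_{i>0}\rH^{2i}(N)$. For $\eta\in G(N)$, set
$\delta(\eta):=q_1^*\eta\cup q_2^*\eta\cup q_3^*\eta^{-1}$, where the $q_i$
are the projections of $N^3$.

If $f$ is an abelian scheme, $\cK$ is the structure sheaf of the graph of
addition, and $v(\cK)$ is homogeneous up to a factor $\delta(\eta)$. This is
why the decomposition of Deninger and Murre~\cite{DM} is compatible with cup
product. Once there are singular fibers, homogeneity can fail, even for
Jacobians of curves with one node; this follows from~\cite{BMSY}
and~\cite[Theorem~0.6]{MSY}. Maulik, Shen and Yin predicted that a
symplectic form restores it.

\begin{conjecture}[{\cite[Conjecture 0.5]{MSY}}]\label{c.main}
Let $f:M\to B$ be a dualizable abelian fibration which is Lagrangian for a
holomorphic symplectic form on $M$. Then, for some choice of $N$ and $\cP$,
there is a class $\eta\in G(N)$ such that
$$
\delta(\eta)\cup v(\cK)\in\rH^{2(\dim M+\dim B)}_{N^3_B}(N^3).
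$$
\end{conjecture}

They call this property \emph{convolution purity}. Our main result is the
following.

\begin{theorem}\label{t.main}
Conjecture~\ref{c.main} is true. Moreover, a class $\eta$ exists for every
choice of $N$ and $\cP$.
\end{theorem}

The proof gives more. Let $\fF$ be the cohomological Fourier transform
defined by $\cP$ and let $\fG$ be its inverse. For $\lambda\in G(N)$, set
$\fF^\lambda:=\lambda\cup\fF$ and $\fG^\lambda:=\lambda^{-1}\cup\fG$. Index
their homogeneous components as in~\ref{p.classes}.

\begin{theorem}[Fourier vanishing]\label{t.FV}
Under the hypotheses of Conjecture~\ref{c.main}, there is a class
$\lambda\in G(N)$ such that
$$
\fG^\lambda_j\circ\fF^\lambda_i=0\quad\text{and}\quad
\fF^\lambda_i\circ\fG^\lambda_j=0\qquad\text{whenever }i+j\neq2g.
$$
\end{theorem}

Half of each theorem was known. The components of $v(\cK)$ below the
expected degree, and the compositions $\fG_j\circ\fF_i$ with $i+j<2g$,
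vanish for every dualizable fibration because of bounds on
supports~\cite{MSY1,MSY}. Such bounds say nothing about the components of
high degree; see~\cite[\S1.4]{MSY} for a discussion of this difficulty.

In~\cite{MSY}, Conjecture~\ref{c.main} is proved for Lagrangian fibrations by
compactified Jacobians, where $\cP$ is Arinkin's sheaf~\cite{Ar}. The method
is to quantize $\cK$ and apply a vanishing theorem of Baranovsky and
Ginzburg, which rests on the algebraic index theorem~\cite{BNT}. We take
from~\cite{MSY} the idea that the missing vanishing should come from a
deformation. However, we do not quantize $N$ or $\cK$, and we do not use the
index theorem. We deform only the complex structure of $M$, in a direction
in which the fibers of $f$ do not survive. The complexes $\cP_y$, for
$y\in N$, are then obstructed, and the obstruction is a nondegenerate element
of $\Ext^2(\cP_y,\cP_y)=\Lambda^2T_yN$. This nondegeneracy is what forces
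the vanishing. In particular, we need no description of $\cP$ or of the
singular fibers.

Two steps of the proof make no reference to dualizability. The first,
Theorem~\ref{t.twistor}, constructs the deformation. It is a version of the
twistor deformations of Kaledin and Verbitsky~\cite{KV,Ka}, in which the
usual hypothesis that $\cO_M$ has no higher cohomology is replaced by
Matsushita's computation of $R^qf_*\cO_M$~\cite{Ma}. The second,
Theorem~\ref{t.van}, locates the Chern character of an obstructed family in
the deformed Hodge filtration. Obstructions were related to Chern characters
by Buchweitz and Flenner~\cite{BF}. The use of Goodwillie's theorem for this
purpose is due to Pridham~\cite{Pr}, and the use of curved algebras to
Bandiera, Lepri and Manetti~\cite{BLM}. Our Hochschild computation is an odd
analogue of the one for Landau--Ginzburg models in~\cite{CT}.

In \S\ref{s.dual}, we collect what we need from~\cite{MSY}. In
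\S\ref{s.twistor}, we construct the deformation of $M$. In
\S\ref{s.chains}, we express the localized Chern character as the trace of a
cyclic cycle of a curved algebra, and in \S\ref{s.van} we compute the
relevant cyclic homology and prove Theorem~\ref{t.van}.
Theorems~\ref{t.main} and~\ref{t.FV} are proved in \S\ref{s.purity}.
Finally, \S\ref{s.proj} shows that the formulas of Deninger and Murre for
the projectors of an abelian scheme carry over to our setting.

\subsection*{Notation}
Manifolds are connected and second countable. Cohomology has rational
coefficients unless others are shown. We write $\cA_X$ for the sheaf of
smooth complex forms on $X$ and $A^*(X)$ for its global sections. Commutators
are graded and signs follow the Koszul rule. We write $\td(X)$ for
$\td(T_X)$, and we often omit pull-backs along projections. A complex on a
fiber product is identified with its direct image on the ordinary product,
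and $\ch$ denotes the Chern character localized on the fiber
product~\cite{Iv}.

\begin{remark}
The full support axiom (B) of~\ref{p.axioms} is not used in the proofs of
Theorems~\ref{t.main} and~\ref{t.FV}.
\end{remark}

\section{Dualizable abelian fibrations}\label{s.dual}

\begin{para}\label{p.axioms}
The map $f$ is \emph{K\"ahler} if $M$ carries a closed real $(1,1)$-form
$\omega$ which, locally over $B$, becomes a K\"ahler form after adding the
pull-back of a K\"ahler form. We fix such an $\omega$.
Following~\cite[\S2.1]{MSY}, $f$ is \emph{dualizable} if the following hold.
\begin{itemize}
\item[(A)] There is an abelian fibration $f^\vee:N\to B$ which, over a dense
Zariski open subset of $B$, is the family of tori dual to $f$.
\item[(B)] The perverse cohomology sheaves of $Rf_*\QQ$ and $Rf^\vee_*\QQ$
are intermediate extensions of local systems on Zariski open subsets of $B$.
\item[(C)] The normalized Poincar\'e bundle extends to
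$\cP\in D^b\mathrm{Coh}(N\times_BM)$, and $\cP$ has a two-sided inverse
$\cP^{-1}$ for the composition of kernels.
\item[(C+)] For infinitely many $n$, the kernels
$\cP^{-1}\circ\cP^{\otimes n}$ and $\cP^{\otimes n}\circ\cP^{-1}$ are
supported in codimension $g$ in $N\times_BN$ and $M\times_BM$.
\item[(D)] The kernel
$\cK:=\cP^{-1}\circ\cO_{\Delta^{\mathrm{sm}}}\circ(\cP\boxtimes\cP)$ is
supported in codimension $g$ in $N^3_B$. Here $\Delta^{\mathrm{sm}}$ is the
small diagonal of $M$.
\end{itemize}
We assume that $f$ is Lagrangian for a holomorphic symplectic form $\sigma$.
Then $\dim B=g$ and $\dim M=\dim N=2g$, and the degree in
Conjecture~\ref{c.main} is $6g$.
\end{para}

\begin{para}\label{p.classes}
We regard the Borel--Moore correspondences of~\cite[\S2.2]{MSY} as cohomology
classes on ordinary products with support in fiber products. The Fourier
transform, its inverse and the convolution class are then
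\begin{align*}
\fF&=\td(B)\ch(\cP),\\
\fG&=\td(B)^{-1}\td(N)\td(M)\ch(\cP^{-1}),\\
\fC&=\td(B)\,q_3^*\td(N)\ch(\cK).
\end{align*}
Write $\fF_i$ and $\fG_i$ for the components in
$\rH^{2g+2i}_{N\times_BM}(N\times M)$. They vanish for $i<0$.

Let $r_k:N^n\times M\to N\times M$ be the projection involving the $k$-th
copy of $N$, and let $\int_M$ denote push-forward to $N^n$. By the definition
of composition,
\begin{equation}\label{e.comp}
\begin{aligned}
\fG_j\circ\fF_i&=\int_Mr_1^*\fF_i\cup r_2^*\fG_j,\\
\fG_k\circ[\Delta^{\mathrm{sm}}]\circ(\fF_i\times\fF_j)
&=\int_Mr_1^*\fF_i\cup r_2^*\fF_j\cup r_3^*\fG_k.
\end{aligned}
\end{equation}
These classes have degrees $2(i+j)$ and $2(g+i+j+k)$ respectively.
\end{para}

\begin{fact}[{\cite[\S2.2]{MSY}}]\label{f.MSY}\leavevmode
\begin{enumerate}
\item $\fG\circ\fF=[\Delta_N]$, $\fF\circ\fG=[\Delta_M]$ and
$\fC=\fG\circ[\Delta^{\mathrm{sm}}]\circ(\fF\times\fF)$.
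\item $\fG_j\circ\fF_i=0$ for $i+j<2g$.
\item $\fC$ has no component of degree less than $6g$.
\end{enumerate}
\end{fact}

Here (i) is Grothendieck--Riemann--Roch, (ii) comes from (C+) and (iii)
from~(D).

\begin{para}\label{p.twist}
For $\lambda\in G(N)$, set $\fC^\lambda:=\delta(\lambda)\fC$. By the
projection formula, Fact~\ref{f.MSY} remains true for $\fF^\lambda$,
$\fG^\lambda$ and $\fC^\lambda$. The three pull-backs of $\td(B)$ act in the
same way on classes supported in $N^3_B$, so
\begin{equation}\label{e.eta}
\fC^\lambda=\delta(\eta)\cup v(\cK),\qquad
\eta=\lambda\td(B)\td(N)^{-1/2}.
\end{equation}
Thus Theorem~\ref{t.main} asks for a $\lambda$ such that $\fC^\lambda$ has
no component of degree greater than $6g$.
\end{para}

\section{The twistor deformation}\label{s.twistor}

\begin{para}\label{p.deformation}
Let $M$ be a complex manifold with local coordinates $w_\alpha$. An element
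$\mu=\sum\mu^\alpha\,\partial/\partial w_\alpha$ of $tA^{0,1}(M,T_M)[[t]]$
acts on $(0,*)$-forms by
$\beta\mapsto\sum\mu^\alpha\wedge\partial\beta/\partial w_\alpha$. We call
$\mu$ a \emph{formal deformation} of $M$ if $(\dbar+\mu)^2=0$.

Given $\mu$ and a smooth manifold $N$, let $F^p\subset\cA_{N\times M}[[t]]$
be the $p$-th power of the ideal generated by the forms
$dw_\alpha-\mu^\alpha$. For $p\leq0$ it is the unit ideal. The substitution
$dw_\alpha\mapsto\mu^\alpha$ has kernel $F^1$ and carries $d$ to
$d_N+\dbar+\mu$. So each $F^p$ is a complex of fine sheaves. For
$Z\subset N\times M$ closed, we write
$$
F^p\rH^*_Z(N\times M)\subset\rH^*_Z(N\times M,\CC)\lt
$$
for the image of $\mathbb H^*_Z(N\times M,F^p)[t^{-1}]$. Note that forms on
$N$ do not contribute to the filtration.
\end{para}

\begin{lemma}\label{l.F}
The filtration $F$ on cohomology is compatible with cup products and with
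pull-back along smooth maps $N'\to N$, and $F^p=0$ for $p>\dim M$. The
component of $\td(M)$ of degree $2i$ lies in $F^i$.
\end{lemma}
\begin{proof}
The first assertions hold already for sheaves. The last is Bott's argument.
The differential on $F^1/F^2$ is a flat partial connection on $T_M^*[[t]]$.
Any connection extending it has curvature in $F^1$, and we compute $\td(M)$
with such a connection.
\end{proof}

For the rest of this section, $f:M\to B$ is a Lagrangian abelian fibration.

\begin{theorem}\label{t.twistor}
After adding to $\sigma$ the pull-back of a closed holomorphic $2$-form on
$B$, there is a formal deformation of $M$ with the following property. Every
point of $B$ has a neighborhood $U$ such that $M_U:=f^{-1}U$ carries a closed
$2$-form $\sigma_t\in F^2$ which is congruent to $\sigma$ modulo $t$ and
cohomologous to $\sigma-t\omega$.
\end{theorem}

\begin{para}\label{p.bracket}
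The Poisson bracket makes the Dolbeault complex $\cA^{0,*}_M$ into a sheaf of
differential graded Lie algebras. In Darboux coordinates with
$\sigma=\sum dp_i\wedge dq_i$,
$$
\{\alpha,\beta\}=\sum_i\Bigl(
\frac{\partial\alpha}{\partial p_i}\wedge\frac{\partial\beta}{\partial q_i}
-\frac{\partial\alpha}{\partial q_i}\wedge\frac{\partial\beta}{\partial p_i}
\Bigr).
$$
Locally $\omega=d\psi$ with $\psi$ of type $(0,1)$. Two choices of $\psi$
differ by an antiholomorphic form, whose brackets vanish. Therefore
$$
\kappa:=\{\psi,\cdot\}\in A^{0,1}(M,T_M),\qquad
\rho:=\tfrac12\{\psi,\psi\}\in A^{0,2}(M)
$$
are globally defined. Both are $\dbar$-closed, and the Jacobi identity gives
$\kappa^2=\{\rho,\cdot\}$ and $\kappa\rho=0$. In particular, $\kappa$ acts as
a derivation on $R^*f_*\cO_M$. Since $f$ is Lagrangian, local coordinates
$z_i$ on $B$ satisfy $\{z_i,z_j\}=0$.
\end{para}

The isomorphism in the next lemma is due to Matsushita~\cite{Ma} in the
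projective case and to Schnell~\cite{Sch} in general. We include a proof
because we need its precise form.

\begin{lemma}\label{l.Mat}
The map of $\cO_B$-algebras $\Phi:\Omega^*_B\to R^*f_*\cO_M$ given by
$dz_i\mapsto[\kappa z_i]$ is an isomorphism, and it carries $d$ to $\kappa$.
\end{lemma}
\begin{proof}
Since $\cO_M$ is the canonical sheaf and $f$ is K\"ahler, the sheaves
$R^qf_*\cO_M$ are torsion free by Takegoshi's theorem~\cite{Ta}. If $\alpha$
is a $\dbar$-closed $(0,q)$-form, then
$f_*(\alpha\wedge\sigma^q\wedge\omega^{g-q})$ is a $\dbar$-closed current of
type $(q,0)$, and it vanishes when $\alpha$ is $\dbar$-exact. This defines an
$\cO_B$-linear map $\Psi:R^qf_*\cO_M\to\Omega^q_B$.

Near a point where $f$ is smooth, choose Darboux coordinates with
$\sigma=\sum dz_i\wedge dw_i$. Then $\kappa z_i=-\iota_i\omega$, where
$\iota_i$ is contraction with $\partial/\partial w_i$. For multi-indices
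$I,J$ of length $q$, we have on the fiber
$$
\Bigl(\bigwedge_{i\in I}\iota_i\omega\Bigr)\wedge dw_J\wedge\omega^{g-q}
=\pm\frac{(g-q)!}{g!}\,\delta_{IJ}\,\omega^g,
$$
with a sign depending only on $q$. So $\Psi\Phi$ is multiplication by a
nonzero constant times the volume of a smooth fiber, and $\Phi$ is split
injective. Both sheaves have rank $\binom gq$. The cokernel of $\Phi$ is thus
a torsion summand of a torsion free sheaf, and it vanishes.

The vector field $\{z_i,\cdot\}$ generates translations of the smooth fibers.
So it acts as zero on $R^*f_*\cO_M$ generically, hence everywhere. Therefore
$\kappa[\kappa z_i]=[\{\rho,z_i\}]=0$, and the derivations $d$ and $\kappa$
agree on generators.
\end{proof}

\begin{para}\label{p.normalize}
Since $\kappa\rho=0$, the section $[\rho]$ of $R^2f_*\cO_M$ is the image
under $\Phi$ of a closed holomorphic $2$-form. If $\tau$ is any closed
holomorphic $2$-form on $B$, then $(f^*\tau)\sigma^{-1}(f^*\tau)=0$. So
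$\sigma+f^*\tau$ is symplectic, with inverse
$\sigma^{-1}-\sigma^{-1}(f^*\tau)\sigma^{-1}$, and $f$ is Lagrangian for it.
Passing to this form leaves $\Phi$ unchanged and adds a fixed nonzero
multiple of $\Phi(\tau)$ to $[\rho]$. We may therefore assume from now on
that $[\rho]=0$ in $R^2f_*\cO_M$.

Let $U\subset B$ be a polydisc. For $x\in tA^{0,1}(M_U)[[t]]$, set
$$
D_x:=\dbar+t\kappa+\{x,\cdot\},\qquad
\Gamma(x):=\dbar x+t\kappa x+\tfrac12\{x,x\}+t^2\rho.
$$
Locally $\Gamma(x)$ is the curvature of $t\psi+x$. Hence
$D_x^2=\{\Gamma(x),\cdot\}$ and $D_x\Gamma(x)=0$. An element
$\phi\in tA^0(M_U)[[t]]$ acts on the solutions of $\Gamma(x)=0$ by the gauge
transformation
$$
e^\phi*x=x-\sum_{n\geq0}\frac{\{\phi,\cdot\}^n}{(n+1)!}\,D_x\phi,
$$
which conjugates $D_x$ by $\exp\{\phi,\cdot\}$.
\end{para}

\begin{lemma}\label{l.local}
The equation $\Gamma(x)=0$ has a solution $x\in t^2A^{0,1}(M_U)[[t]]$. Any two
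such solutions are related by a gauge transformation $e^\phi$, and the
operator $\exp\{\phi,\cdot\}$ is unique.
\end{lemma}
\begin{proof}
By Lemma~\ref{l.Mat} and Cartan's Theorem~B, $(\rH^*(M_U,\cO),\kappa)$ is the
holomorphic de Rham complex of $U$. It is exact except for the constants.

Choose $x_2$ with $\dbar x_2=-\rho$. Then $\Gamma(t^2x_2)=O(t^3)$. Suppose
$x=O(t^2)$ and $\Gamma(x)=t^r\Gamma_r+t^{r+1}\Gamma_{r+1}+\cdots$ with
$r\geq3$. From $D_x\Gamma(x)=0$ we get $\dbar\Gamma_r=0$ and
$\kappa\Gamma_r=-\dbar\Gamma_{r+1}$. By exactness there are $(0,1)$-forms
$\alpha,\beta$ with $\dbar\alpha=0$ and
$\Gamma_r+\kappa\alpha+\dbar\beta=0$. Since $r\geq3$, the element
$x+t^{r-1}\alpha+t^r\beta$ is $O(t^2)$ and its curvature is $O(t^{r+1})$. In
the limit we obtain a solution.

Let $x,x'$ be two solutions with $x'-x=t^r\alpha+O(t^{r+1})$, $r\geq2$.
Comparing the coefficients of $t^r$ and $t^{r+1}$ in the two equations shows
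that $\dbar\alpha=0$ and that $\kappa\alpha$ is $\dbar$-exact. So
$\alpha=\kappa\phi'+\dbar\phi''$ with $\phi'$ holomorphic. For
$\phi=-t^{r-1}\phi'-t^r\phi''$ we have $e^\phi*x=x'+O(t^{r+1})$. The product
of these successive corrections converges.

Finally, suppose $e^\phi*x=x$. Then $D_x\phi=0$. The leading coefficient of
$\phi$ is holomorphic and its class is killed by $\kappa$, so it is constant.
Subtracting it and repeating, we find that $\phi\in\CC[[t]]$. Hence
$\{\phi,\cdot\}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.twistor}]
Cover $B$ by polydiscs $U_i$ and choose solutions $x_i$ as in
Lemma~\ref{l.local}. Then $\mu_i:=t\kappa+\{x_i,\cdot\}$ is a formal
deformation of $M_{U_i}$. With $\xi=t\psi+x_i$, the equation
$\dbar\xi+\frac12\{\xi,\xi\}=0$ gives
$$
\sigma-t\omega-dx_i=\sigma-d\xi
=\sum_k\Bigl(dp_k+\frac{\partial\xi}{\partial q_k}\Bigr)\wedge
\Bigl(dq_k-\frac{\partial\xi}{\partial p_k}\Bigr).
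$$
This form is closed and lies in $F^2$.

By the uniqueness in Lemma~\ref{l.local}, the operators
$\exp\{\phi,\cdot\}$ relating $x_j$ to $x_i$ over small polydiscs patch
together over $U_i\cap U_j$. They form a cocycle with values in the sheaf of
groups $\exp(t\cA^0_M(T_M)[[t]])$. Using a partition of unity order by order
in $t$, we write this cocycle as $g_i^{-1}g_j$. The transforms of the $\mu_i$
by the $g_i$ then glue to a formal deformation of $M$.

Each $g_i$ acts on forms by the exponential of a Lie derivative. This action
transports the ideal $F^1$, and it is the identity modulo $t$ and on
cohomology. So we can take $\sigma_t=g_i(\sigma-t\omega-dx_i)$.
\end{proof}

\section{Chern characters and cyclic chains}\label{s.chains}

\begin{para}\label{p.setup}
In this section and the next, $N$ and $M$ are arbitrary complex manifolds and
$\mu$ is a formal deformation of $M$. Let $Z\subset N\times M$ be a closed
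analytic subset which is proper over $N$, and let $P$ be a perfect complex
supported in $Z$. We assume that $P$ has local free resolutions of uniformly
bounded length and rank. This holds for any bounded coherent complex after
restriction to a relatively compact open set. Write $P_y$ for the derived
restriction of $P$ to $\{y\}\times M$.

By a theorem of Block~\cite{Bl}, extended to noncompact manifolds
in~\cite{CHL}, the derived category of such complexes is equivalent to the
homotopy category of bounded $\ZZ$-graded smooth vector bundles with a flat
antiholomorphic superconnection. (For us a superconnection always has total
degree one.) Let $E$ represent $P$. The part of form degree zero of its
superconnection is a differential $d_E$, which is exact off $Z$, and $\ch(P)$
is the localized Chern character of $(E,d_E)$.

Let $\fn\subset\cA_{N\times M}$ be the ideal generated by the $dw_\alpha$ and
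all $1$-forms on $N$. Modulo $\fn$ the superconnection becomes a flat
superconnection $\EE$ along $M$. Set
$$
\cE:=\Gamma\bigl(N\times M,(\cA/\fn)\otimes\End E\bigr),\qquad
\dbar_E:=[\EE,\cdot].
$$
This is a differential graded algebra over $C^\infty(N)$. Its restriction
$\cE_y$ to $\{y\}\times M$ has cohomology algebra $\Ext^*(P_y,P_y)$.

Off $Z$, choose a bundle map $\theta_0$ with $[d_E,\theta_0]=1$. Then
$\dbar_E\theta_0$ is closed and unipotent, and
$\theta:=\theta_0(\dbar_E\theta_0)^{-1}$ satisfies
\begin{equation}\label{e.theta}
\dbar_E\theta=1\quad\text{on }N\times M\setminus Z.
\end{equation}
\end{para}

\begin{lemma}\label{l.super}
Let $Z'$ be a closed neighborhood of $Z$. There is a superconnection $\DD$ on
$E$ which reduces to $\EE$ modulo $\fn$ and whose curvature $R$ vanishes off
$Z'$. The form $\str(R^j)/j!$ represents $(-2\pi i)^j\ch_j(P)$ in
$\rH^{2j}_{Z'}(N\times M,\CC)$.
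\end{lemma}
\begin{proof}
Begin with any lift $\DD$ of $\EE$. Its curvature has coefficients in $\fn$.
If they lie in $\fn^r$, then, off $Z$, the curvature of $\DD-\theta R$ is
$(1-[\DD,\theta])R+(\theta R)^2$, with coefficients in $\fn^{r+1}$. Since
$\fn$ is nilpotent, we reach a flat lift off $Z$. We glue it to the original
lift by a cutoff function.

The last statement is the Chern--Weil description of the localized Chern
character~\cite{BB,Qu}. The class does not depend on the superconnection,
because flat superconnections on an exact complex are all homotopic. The
usual representative comes from a connection $\nabla_0$ which, off $Z'$,
commutes with $d_E$ and with a contraction $\theta_0$ of square zero. There,
the path $d_E+\nabla_0-s\theta_0\nabla_0^2$, $0\leq s\leq1$, ends at a flat
superconnection, and its Chern and transgression forms vanish.
\end{proof}

\begin{para}\label{p.curved}
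Fix $Z'$ such that the complement of $Z'$ is homotopy equivalent, by
inclusion, to the complement of $Z$, and fix $\DD$ as in Lemma~\ref{l.super}.
Set
$$
S:=A^*(N),\qquad\cR:=A^*(N\times M,\End E),\qquad\nabla:=[\DD,\cdot].
$$
Besides its total degree, $\cR$ is graded by the form degree $e$ along $N$
and by the \emph{Hodge degree} $p$, which counts the $dw_\alpha$.

We transport $d$, $\nabla$ and $R$ by the algebra automorphism of $\cR[[t]]$
which sends $dw_\alpha-\mu^\alpha$ to $dw_\alpha$ and fixes the part of Hodge
degree zero. They become power series in $t$, and $F$ becomes the filtration
by Hodge degree. We have $\nabla^2=[R,\cdot]$ and $\nabla R=0$, and $\nabla$
lowers neither $e$ nor $p$. Writing $m$ for the exponent of $t$, every term
of $R$ has $m+e+p\geq1$.

The part of $R$ with $e=p=0$ has the form $to+O(t^2)$, where $o\in\cE$ is
$\dbar_E$-closed. We call
$$
o_y\in\Ext^2(P_y,P_y),
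$$
the class of its restriction, the \emph{obstruction class}. It does not
depend on the lift $\DD$, since another lift changes $o$ by a coboundary.
\end{para}

\begin{para}\label{p.chains}
Consider the normalized Hochschild chains of length $k$,
$$
r_0[r_1|\cdots|r_k]\in\cR\otimes_S\bigl((\cR/S)[1]\bigr)^{\otimes_Sk}.
$$
They carry four standard operators: $b_0$ inserts $R$ in every position
inside the brackets, $b_1$ applies $\nabla$ to every entry, $b_2$ is the
Hochschild boundary of the graded algebra $\cR$, and $\sB$ is Connes'
operator. With $u$ a variable of degree $2$, the operator
$$
\bd:=b_0+b_1+b_2+u\sB
$$
has degree one and square zero~\cite{GJ,BW}.

The choice of completion matters. If $x$ is a chain of length $k$, of degree
$e$ along $N$ and of total Hodge degree $p$, we define the \emph{order} of
$t^mu^ax$, for $m,a\in\ZZ$, to be
\begin{equation}\label{e.order}
10(m+e+p)+9a-4k.
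\end{equation}
Let $\bC$ be the complex which, in each degree, consists of the formal sums
of such terms with only finitely many terms below any given order. We say
that an operator has order $\geq n$ if it raises orders by at least $n$. Then
$b_1$, $b_2$, $u\sB$ and $b_0$ have orders $\geq0$, $\geq4$, $\geq5$ and
$\geq6$ respectively.

Let $\bG^r\subset\bC$ be the subcomplex of sums of terms with $a+p\geq r$.
The supertrace of the terms of length zero is a chain map
$$
\bC\to A^*(N\times M)\lt[u^{\pm1}].
$$
Indeed, $b_0$ and $\sB$ increase length and supertraces kill commutators.
For length zero and fixed degree, $a$, $e$ and $p$ are bounded, so $m$ is
bounded below. This map sends $\bG^r$ into $\sum_au^aF^{r-a}[t^{-1}]$.
\end{para}

\begin{proposition}\label{p.trace}\leavevmode
\begin{enumerate}
\item The supertrace induces an $\rH^*(N,\CC)\lt[u^{\pm1}]$-linear map
$$
\str_Z:\rH^*(\bC)\to\rH^*_Z(N\times M,\CC)\lt[u^{\pm1}].
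$$
It commutes with restriction to a point of $N$, and it sends the cycles of
$\bG^r$ into $\sum_au^aF^{r-a}\rH^*_Z(N\times M)$.
\item There are a cycle $c\in\bC$ of degree zero and a constant
$\epsilon\neq0$ with $\str_Z(c)=\sum_j(\epsilon/u)^j\ch_j(P)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) For $W\subset N\times M$ open, let $\bC_W$ and $\bG^r_W$ be the
complexes built in the same way from forms on $W$. Suppose that $W$ does not
meet $Z$, and let $\Theta$ be multiplication of the entry $r_0$ by $\theta$.
By~\eqref{e.theta}, $[\bd,\Theta]-1$ has positive order. So $[\bd,\Theta]$ is
invertible on $\bC_W$ and on $\bG^r_W$, and these complexes are acyclic.

Take $W=N\times M\setminus Z$. Then $\bC$ is quasi-isomorphic to the shifted
cone of $\bC\to\bC_W$, and likewise for $\bG^r$. The supertrace maps this cone
to the relative de Rham complex of $(N\times M,W)$. This defines $\str_Z$,
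and its properties follow from the construction.

(ii) Consider the curved algebra $\CC[\mathsf r]$, with zero differential and
with curvature $\mathsf r$ of degree $2$. Grade its normalized chains by the
total exponent $n$ of $\mathsf r$. The operator $b_2+u\sB$ preserves $n$, and
$b_0$ raises it by one. The Hochschild--Kostant--Rosenberg map carries
$u\sB$ to $ud$ and $b_0$ to $\pm d\mathsf r\wedge$. For $n>0$, the piece of
exponent $n$ is therefore acyclic for $b_2+u\sB$ once $u$ is inverted. So we
can solve successively for a $\bd$-cycle $\sum c_n$ of degree zero with
$c_0=1$. Its part $\varphi$ of length zero satisfies
$u\,d\varphi=\pm\varphi\,d\mathsf r$, whence $\varphi=\exp(\pm\mathsf r/u)$.

Now substitute $R$ for $\mathsf r$. A term of $c_n$ of length $k$ has
$k\leq n$ and $a=k/2-n$. Its image has order at least
$$
10n+9(k/2-n)-4k\geq n.
$$
So the sum converges to a cycle $c\in\bC$ with supertrace
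$\str\exp(\pm R/u)$.

It remains to identify the supports. We may compute in the cohomology of the
pair $(N\times M,W)$, where $W$ is now the complement of $Z'$. On $W$ we have
$R=0$ and $c=1$, and $\theta':=\theta(\nabla\theta)^{-1}$ satisfies
$\nabla\theta'=1$. Using $\theta'$ in place of $\theta$, the chain
$\Theta[\bd,\Theta]^{-1}(1)$ has boundary $1$. Its terms of length zero are
multiples of positive powers of $\theta'$. These have negative degree, so
their supertraces vanish. Any other chain with boundary $1$ differs from this
one by a boundary. Thus $\str_Z(c)$ is represented by the relative cocycle
$(\str\exp(\pm R/u),0)$, and we conclude by Lemma~\ref{l.super}.
\end{proof}

Let $\overline\bC$ be the quotient of $\bC$ by the terms of positive Hodge
degree. The next lemma is Goodwillie's theorem~\cite{Go}, with a bound on the
powers of $u$.

\begin{lemma}\label{l.lift}
The projection $\bC\to\overline\bC$ is a quasi-isomorphism. It has an
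$S\lt[u^{\pm1}]$-linear section which is a chain map, does not lower $e$, and
sends terms with $a\geq r$ into $\bG^r$.
\end{lemma}
\begin{proof}
Write $\bd=\bd_0+\bd'$, where $\bd_0$ preserves the Hodge degree and $\bd'$
raises it. The operator $\bd'$ is $S$-linear of order $\geq6$. Let $D$ be the
derivation of $\cR$ which multiplies by the Hodge degree. It commutes with
the part of $\nabla$ occurring in $\bd_0$ and kills the part $R_0$ of $R$
occurring in $\bd_0$.

Rinehart's formula~\cite[\S4.1]{Lo} provides operators $e_D$ and $E_D$ with
$$
[b_2+u\sB,\,e_D+uE_D]=up\quad\text{in Hodge degree }p.
$$
Here $e_D$ applies $D$ to the last entry and multiplies it into $r_0$, and
$E_D$ is a sum of cyclic permutations preceded by $1$, with $D$ applied to an
entry to the left of $r_0$. These operators commute with the part of $b_1$ in
$\bd_0$, because $D$ does. They also commute with insertion of $R_0$:
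inserting before or after produces the same words, apart from words
containing $DR_0=0$.

Hence $H:=(u^{-1}e_D+E_D)/p$ satisfies $[\bd_0,H]=1$ in positive Hodge
degree. It has order $\geq-5$ and lowers $a$ by at most one. So $[\bd',H]$
has positive order and does not lower $a+p$. It follows that
$H':=H(1+[\bd',H])^{-1}$ contracts the kernel of the projection. The required
section is $x\mapsto x-H'\bd'x$.
\end{proof}

\section{Vanishing}\label{s.van}

If the complexes $P_y$ could be deformed along $\mu$ in a flat family over
$N$, we could choose $R$ with no part of Hodge degree zero, and $\ch_j(P)$
would lie in $F^j$. The following theorem says that a nondegenerate
obstruction costs at most $g$ steps of the filtration.

\begin{theorem}\label{t.van}
In the setting of~\ref{p.setup}, suppose that the following hold for every
$y\in N$.
\begin{enumerate}
\item The space $V_y:=\Ext^1(P_y,P_y)$ has dimension $2g$, and
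$\Ext^*(P_y,P_y)$ is the exterior algebra $\Lambda V_y$.
\item The obstruction class satisfies $o_y^g\neq0$.
\item The localized Chern character of $P_y$ is not zero.
\end{enumerate}
Then there is a class $\lambda\in1+\bigoplus_{i>0}\rH^{2i}(N,\CC)\lt$ such
that, for every $j$, the component of $\lambda\cup\ch(P)$ of degree $2j$ lies
in $F^{j-g}\rH^{2j}_Z(N\times M)$.
\end{theorem}

We will show that $\bC$ is equivalent to the de Rham complex of a flat line
bundle on $N$. A \emph{contraction} of a complex $(X,d)$ onto a graded module
$Y$ consists of chain maps $i:Y\to X$ and $\pi:X\to Y$ and a homotopy $h$
such that
$$
\pi i=1,\qquad1-i\pi=[d,h],\qquad hi=0,\qquad\pi h=0,\qquad h^2=0.
$$
Given the first two conditions, the others can always be arranged by changing
$h$.

\begin{lemma}\label{l.contract}
The spaces $V_y$ form a smooth vector bundle $V$ on $N$. There is a
$C^\infty(N)$-linear contraction of $(\cE,\dbar_E)$ onto
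$\Gamma(N,\Lambda V)$ with $i(1)=1$.
\end{lemma}
\begin{proof}
We first work over a small ball in $N$ and trivialize $E$ along it. Then
$\dbar_E$ is a smooth family of elliptic complexes on $M$. Choose a compactly
supported function $\chi$ on $M$ which is $1$ near all the fibers of $Z$ over
the ball. Let $K'$ be multiplication by the compactly supported cocycle
$1-\dbar_E((1-\chi)\theta)$. By ellipticity, there is a properly supported
pseudodifferential operator $Q$ such that $K'':=1-[\dbar_E,Q]$ gains one
derivative. Then $K:=K'K''K'$ is a chain map homotopic to the identity. It
gains one derivative, has compactly supported kernel and depends smoothly on
$y$. In particular, it is compact on every Sobolev space.

After shrinking the ball, a small circle about $1$ avoids the spectra of all
the $K_y$. The corresponding Riesz projector commutes with $\dbar_E$, and its
image is a complex of smooth vector bundles of finite rank. On its kernel,
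$1-K$ is invertible and null-homotopic, so the kernel is contractible. The
fiberwise cohomology of the image has constant rank by hypothesis (i), so the
image contracts smoothly onto its cohomology.

This gives $V$ and local contractions. Patching the maps $i$ and $\pi$ by a
partition of unity gives chain maps with $\pi i=1$, and we may take $i(1)=1$.
The map $1-i\pi$ is locally null-homotopic, and we patch the homotopies in
the same way.
\end{proof}

\begin{para}\label{p.perturb}
We use the perturbation lemma~\cite{Cr}. Suppose given a contraction of
$(X,d)$ onto $Y$ and an operator $\beta$ such that $(d+\beta)^2=0$ and
$\sum(-h\beta)^n$ converges. Then
$$
d_Y:=\pi\beta(1+h\beta)^{-1}i
$$
is a differential on $Y$, and $(1+h\beta)^{-1}i:(Y,d_Y)\to(X,d+\beta)$ is a
homotopy equivalence.

If the contraction is $S$-linear and $\beta$ satisfies the Leibniz rule over
$S$, then this equivalence is $S$-linear and $d_Y$ satisfies the Leibniz
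rule. Indeed, taking the commutator with $s\in S$ replaces one factor $\beta$
by $ds$, and the unwanted terms contain $hi$, $\pi h$ or $h^2$.
\end{para}

\begin{proposition}\label{p.line}
Let $L:=\Lambda^{2g}V$, placed in degree $2g$. There are a flat connection
$\nabla_L$ on $L$, whose coefficients are Laurent series in $t$, and an
$S\lt[u^{\pm1}]$-linear quasi-isomorphism
$$
J:\bigl(A^*(N,L)\lt[u^{\pm1}],\nabla_L\bigr)\to\bC
$$
which does not lower $e$ and sends $u^rA^*(N,L)\lt$ into $\bG^r$.
\end{proposition}
\begin{proof}
By Lemma~\ref{l.lift}, it suffices to construct a quasi-isomorphism to
$\overline\bC$ which lowers neither $a$ nor $e$. We apply~\ref{p.perturb}
three times. All modules are completed for the order~\eqref{e.order}, and no
operator below lowers $a$ or $e$. We write $T$ for any operator of order
$\geq5$ which strictly increases $a+e$, and $T'$ for any operator of order
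$\geq8$.

First, the part of $\cR$ of Hodge degree zero is
$S\otimes_{C^\infty(N)}\cE$. The contraction of Lemma~\ref{l.contract} passes
to the quotient by the unit and to tensor products. It contracts
$(\overline\bC,\dbar_E)$ onto the forms on $N$ with values in the normalized
chains of $\Lambda V$, by maps of order zero. The perturbation $\bd-\dbar_E$
is the sum of $b_2$, $u\sB$, $b_0$ and a part of $b_1$ of order $\geq10$. So
the new differential has the form
$$
b_\Lambda+tb_o+T+T'.
$$
Here $b_\Lambda$, of order $4$, is the Hochschild boundary of $\Lambda V$,
and $tb_o$, of order $6$, inserts $to_y$.

Second, by the Hochschild--Kostant--Rosenberg theorem for the free graded
commutative algebra $\Lambda V$, the homology of $b_\Lambda$ in length $k$ is
$\Lambda V\otimes\Sym^kV$. The factor $\Sym^kV$ has degree zero. On this
homology, $b_o$ acts up to sign as multiplication by the differential
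$do_y\in V_y\otimes V_y$ of $o_y\in\Lambda^2V_y$. The chains of each length
form a vector bundle of finite rank on which $b_\Lambda$ has constant rank.
So there is a contraction onto the homology in which $i$ and $\pi$ preserve
length and $h$ has order $-4$. The perturbation has order $\geq5$, so the
series converges. Since $6-4+6=8$, the new differential has the form
$$
\pm t\,do+T+T'.
$$

Third, hypothesis (ii) says that $o_y$ is nondegenerate. So
$do_y=\sum\zeta_k\otimes\zeta_k'$, where $(\zeta_k)$ and $(\zeta_k')$ are
bases of $V_y$. Multiplication by $do_y$ is then the Koszul differential of
the regular sequence $\zeta_1',\dots,\zeta_{2g}'$ in $\Sym V_y$. Its
cohomology is $\Lambda^{2g}V_y\otimes\Sym^0V_y=L_y$. We obtain a contraction
for $t\,do$ onto $L$ whose homotopy $h$ has order $-6$. The operator $hT'$
has order $\geq2$. The operator $hT$ has order $\geq-1$ and increases $a+e$.
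But $\Lambda V\otimes\Sym V$ lies in degrees between $0$ and $2g$, so $a+e$
takes only finitely many values in each total degree. A nonzero product of
the operators $hT$ and $hT'$ therefore has a bounded number of factors $hT$.
Thus the series converges once more.

We are left with $A^*(N,L)\lt[u^{\pm1}]$, with a differential which
satisfies the Leibniz rule and does not lower $a$. For degree reasons, it
sends a section of $L$ to a $1$-form with values in $L$. So it is a flat
connection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.van}]
By Proposition~\ref{p.line}, the cycle $c$ of Proposition~\ref{p.trace} is
cohomologous to
$$
J\Bigl(\sum_{i\geq0}u^{-g-i}s_i\Bigr),\qquad
s_i\in A^{2i}(N,L)\lt,\quad\nabla_Ls_i=0.
$$
If $s_0$ were zero, this cycle would restrict to zero at every $y\in N$,
contradicting hypothesis (iii). So $s_0\neq0$.

We claim that the leading coefficient $s$ of $s_0$ vanishes nowhere. On the
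open set where $s\neq0$, the equation $\nabla_Ls_0=0$ forces the polar part
of $\nabla_L$ in $t$ to vanish, and $s$ to be parallel for the constant term
of $\nabla_L$. That constant term is a smooth connection on all of $N$. So
$s$ cannot reach zero along a path starting in this open set. The claim
follows since $N$ is connected.

Thus $\gamma_i:=s_i/s_0$ is a closed form in $A^{2i}(N)\lt$, with
$\gamma_0=1$, and $c$ is cohomologous to
$(\sum u^{-i}\gamma_i)\,J(u^{-g}s_0)$. The cycle $J(u^{-g}s_0)$ has degree
zero and lies in $\bG^{-g}$. By Proposition~\ref{p.trace}, we obtain
$$
\sum_j(\epsilon/u)^j\ch_j(P)
=\Bigl(\sum_iu^{-i}[\gamma_i]\Bigr)\Bigl(\sum_ju^{-j}\alpha_j\Bigr),
\qquad\alpha_j\in F^{j-g}\rH^{2j}_Z(N\times M).
$$
Set $u=\epsilon$ and take $\lambda=(\sum\epsilon^{-i}[\gamma_i])^{-1}$.
\end{proof}

\section{Convolution purity}\label{s.purity}

We return to the setting of \S\ref{s.dual} and give $M$ the formal
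deformation of Theorem~\ref{t.twistor}. Choose an exhaustion
$B_1\subset B_2\subset\cdots$ of $B$ by connected, relatively compact,
subanalytic open sets, and write $M_n$ and $N_n$ for their inverse images.
All the cohomology groups below are finite dimensional over $B_n$, and the
corresponding groups over $B$ are their inverse limits.

\begin{lemma}\label{l.nondeg}
Let $P$ be the restriction to $N_n\times M_n$ of $\cP$ or of the transpose of
$\cP^{-1}$. Then $P$ satisfies the hypotheses of Theorem~\ref{t.van}, with
$Z=N_n\times_{B_n}M_n$.
\end{lemma}
\begin{proof}
In both cases $P$ is an invertible kernel, and $P_y$ is the image of the
skyscraper sheaf $\cO_y$ under the associated equivalence. So
$\Ext^*(P_y,P_y)=\Lambda T_yN$. This is (i).

Since $Z$ is proper over the connected manifold $N_n$, the class
$\ch_g(P_y)\in\rH^{2g}_c(M_n)$ does not depend on $y$. The Fourier transform
of a torus exchanges the class of a point and the fundamental class up to
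sign. So this class is $\pm[A]$, with $A$ a smooth fiber of $f$. It is
nonzero because $\int_A\omega^g>0$. This is (iii).

For (ii), fix $y$ and a neighborhood $U\subset B_n$ of $f^\vee(y)$ as in
Theorem~\ref{t.twistor}. By Lemma~\ref{l.super}, we can compute $o_y$ with a
superconnection on $\{y\}\times M_U$ whose curvature $R$ has compact support.
Since $A$ is Lagrangian,
$$
\int_{M_U}\sigma_t^g\wedge\str(R^g)
=C\int_A(\sigma-t\omega)^g=C(-t)^g\int_A\omega^g
$$
for a constant $C\neq0$. On the other hand,
$\sigma_t^g\wedge F^1\subset F^{2g+1}=0$, and $R\equiv to+O(t^2)$ modulo
$F^1$. Comparing the coefficients of $t^g$ gives
\begin{equation}\label{e.nonzero}
\int_{M_U}\sigma^g\wedge\str(o^g)\neq0.
\end{equation}

Suppose $o^g=\dbar_E\beta$. Outside a compact set $\beta$ is closed, so
$\beta=\dbar_E(\theta\beta)$ there. Using a cutoff function, we may therefore
assume that $\beta$ has compact support. Then
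$\sigma^g\wedge\str(o^g)=d(\sigma^g\wedge\str\beta)$, which
contradicts~\eqref{e.nonzero}. Hence $o_y^g\neq0$.
\end{proof}

\begin{proposition}\label{p.upper}
For each $n$ there is a class
$\lambda\in1+\bigoplus_{i>0}\rH^{2i}(N_n,\CC)\lt$ such that, over $B_n$,
$\fG^\lambda_j\circ\fF^\lambda_i=0$ for $i+j>2g$ and $\fC^\lambda$ has no
component of degree greater than $6g$.
\end{proposition}
\begin{proof}
Apply Theorem~\ref{t.van} to the two kernels of Lemma~\ref{l.nondeg}. The
Todd classes of $B$ and $N$ in~\ref{p.classes} can be absorbed in the twists,
and that of $M$ is controlled by Lemma~\ref{l.F}. We obtain classes
$\lambda,\lambda'$ with
$$
(\lambda\fF)_i\in F^i\quad\text{and}\quad(\lambda'\fG)_i\in F^i
\quad\text{for all }i.
$$
By Lemma~\ref{l.F}, the integrands in~\eqref{e.comp}, formed with these
classes, lie in $F^{i+j}$ and $F^{i+j+k}$. They vanish as soon as the index
exceeds $\dim M=2g$.

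In particular, $(\lambda'\fG)\circ(\lambda\fF)$ has no component of degree
greater than $4g$. By Fact~\ref{f.MSY}(i), this composition is the direct
image of $\lambda\lambda'$ under the diagonal of $N_n$. Pushing it forward by
the proper projection $N_n\times_{B_n}N_n\to N_n$, we find that
$\lambda\lambda'=1$. So $\lambda'\fG=\fG^\lambda$, and both assertions follow
from the vanishing of the integrands.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t.main} and~\ref{t.FV}]
We must make $\lambda$ rational and independent of $n$. Regard $G(N_n)$ as an
algebraic group over $\QQ$; the logarithm identifies it with a vector group.
Consider the rational vector
$$
\mathbf w:=\bigl((\fG_j\circ\fF_i)_{i,j},\,\fC\bigr)
$$
over $B_n$. Twisting by $\lambda$ is a linear action of $G(N_n)$ on the finite
dimensional space in which $\mathbf w$ lies. Explicitly,
$\fC\mapsto\delta(\lambda)\fC$ and
$$
\fG^\lambda_j\circ\fF^\lambda_i
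=\sum_{k,l}q_1^*\lambda_k\cup q_2^*(\lambda^{-1})_l\cup
(\fG_{j-l}\circ\fF_{i-k}),
$$
where $\lambda_k$ is the component of $\lambda$ of degree $2k$.

Let $\mathbf w_0$ be obtained from $\mathbf w$ by keeping only the entries
with $i+j=2g$ and the component of $\fC$ of degree $6g$. By
Fact~\ref{f.MSY}, $\mathbf w$ has no terms of lower degree than these. So the
conclusion of Proposition~\ref{p.upper} is equivalent to the equation
$$
\lambda\cdot\mathbf w=\mathbf w_0.
$$
Its solutions form a subvariety $X_n\subset G(N_n)$ defined over $\QQ$, which
is nonempty because it has a point over $\CC\lt$. It is a coset of the
stabilizer of $\mathbf w$. In characteristic zero, that stabilizer is a
linear subspace. So $X_n$ is an affine subspace defined over $\QQ$, and
$X_n(\QQ)\neq\emptyset$.

The sets $X_n(\QQ)$ form an inverse system of nonempty finite dimensional
affine spaces under restriction. The images in each $X_n(\QQ)$ stabilize, so
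the inverse limit is nonempty. An element of it is a class $\lambda\in G(N)$
such that, over all of $B$, $\fC^\lambda$ is homogeneous of degree $6g$ and
$\fG^\lambda_j\circ\fF^\lambda_i=0$ for $i+j\neq2g$. By~\eqref{e.eta}, this
proves Theorem~\ref{t.main}.

The remaining identity in Theorem~\ref{t.FV} is now formal. Drop $\lambda$
from the notation and set $\mathsf e_i:=\fG_{2g-i}\circ\fF_i$. Then
$\fG\circ\fF_i=\mathsf e_i=\fG_{2g-i}\circ\fF$, so
\begin{equation}\label{e.ei}
\fF_i=\fF\circ\mathsf e_i,\qquad\fG_{2g-i}=\mathsf e_i\circ\fG.
\end{equation}
Hence $\mathsf e_k\circ\mathsf e_i=\fG_{2g-k}\circ\fF_i$, which equals
$\mathsf e_i$ if $k=i$ and vanishes otherwise. Therefore
$\fF_i\circ\fG_{2g-k}=\fF\circ\mathsf e_i\circ\mathsf e_k\circ\fG=0$ for
$k\neq i$.
\end{proof}

\section{Projectors and cup products}\label{s.proj}

In~\cite[Theorem~0.6]{MSY}, a multiplicative decomposition of $Rf_*\QQ$ is
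deduced from convolution purity by diagonalizing a derivation. Since a single
$\lambda$ gives us both purity and Fourier vanishing, we can write the
projectors down as Deninger and Murre do for abelian schemes.

\begin{corollary}\label{c.proj}
With $\lambda$ as in \S\ref{s.purity}, the relative correspondences
$$
\Pi_i:=\fF^\lambda_i\circ\fG^\lambda_{2g-i},\qquad
\Pi^\vee_i:=\fG^\lambda_i\circ\fF^\lambda_{2g-i}\qquad(0\leq i\leq2g)
$$
are complete systems of orthogonal projectors of $Rf_*\QQ$ and
$Rf^\vee_*\QQ$. They satisfy
$\fF^\lambda\circ\Pi^\vee_{2g-i}=\Pi_i\circ\fF^\lambda=\fF^\lambda_i$, and
$$
\Pi_k\circ[\Delta^{\mathrm{sm}}]\circ(\Pi_i\times\Pi_j)=0
\quad\text{unless }k=i+j.
$$
\end{corollary}
\begin{proof}
We again drop $\lambda$. We have $\Pi^\vee_{2g-i}=\mathsf e_i$ and
$\Pi_i=\fF\circ\mathsf e_i\circ\fG$, and the $\mathsf e_i$ are orthogonal
projectors with sum $\fG\circ\fF=[\Delta_N]$. With~\eqref{e.ei}, this gives
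everything but the last assertion. For that, note that
$$
\fG_{2g-k}\circ[\Delta^{\mathrm{sm}}]\circ(\fF_i\times\fF_j)
=\mathsf e_k\circ\fC\circ(\mathsf e_i\times\mathsf e_j).
$$
The left side has degree $6g+2(i+j-k)$ by~\eqref{e.comp}, and the right side
has degree $6g$. So both vanish unless $k=i+j$.
\end{proof}

\begin{remark}
The following comparison with~\cite{MSY} is not needed above. Arinkin, Block
and Pantev~\cite{ABP} show that a Fourier--Mukai equivalence whose kernel is
a sheaf transports formal deformations to quantizations. For the Poincar\'e
kernel, the deformation of Theorem~\ref{t.twistor} should go to a
quantization of $N$ with Poisson bivector $y\mapsto o_y$. The curved algebra
$(\Lambda T_yN,\,to_y)$ is Koszul dual to the Weyl algebra, and
Proposition~\ref{p.line} reflects the fact that the Hochschild homology of
the Weyl algebra is one dimensional. The algebraic index theorem would
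compute the twist $\lambda$ in terms of the quantization. For
Conjecture~\ref{c.main}, its existence is enough.
\end{remark}

\end{document}
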